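\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{propA}{Proposition A (Critical cycles)}
\newtheorem*{thmB}{Theorem B (Global counting)}
\newtheorem*{mainthm}{Main Theorem (Counting Theorem)}
\newtheorem*{thmC}{Theorem C (Counting Theorem for periodic points)}
\newtheorem*{corD}{Corollary D (Growth rate inequality)}
\newtheorem*{corE}{Corollary E (A topological Fatou inequality)}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Coin}{\operatorname{Coin}}
\newcommand{\ind}{\operatorname{Ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\sign}{\operatorname{sign}}
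\newcommand{\NN}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\title{A counting theorem for periodic points of\\ branched coverings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound from below the number of periodic points of branched coverings of the two-sphere, with no assumption on the critical orbits. Let $f$ be such a map, of degree $d$ with $|d|\geq 2$ and with $m$ critical values. If $f$ is of class $C^1$, we show that $f^n$ has at least $|1+d^n|-mn$ \emph{distinct} fixed points for every $n$. This answers Shub's growth rate question for all $C^1$ branched coverings, and in particular for all $C^1$ maps with finitely many singular points. Without smoothness, the number of fixed points of $f^n$ is still at least $(1-o(1))|d|^n$, unless $f^2$ has a totally invariant point which is not a sink; this exception cannot be removed. Both results come from a sharp estimate for a single map. Its proof is an index count, as in the separation theorems of Goldberg--Milnor and Benini--Fagella, but for maps which have no invariant rays.
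\end{abstract}

\section{Introduction}

Let $f:S^2\to S^2$ be a continuous map of degree $d$, with $|d|\geq 2$, and let
\[
N_n(f):=\#\Fix(f^n)\in\{0,1,\dots,\infty\}
\]
be the number of fixed points of its $n$-th iterate, counted \emph{without} multiplicity. By the Lefschetz--Hopf Theorem the indices of these points add up to $1+d^n$. We want to know when this algebraic count reflects the true number of periodic points.

For rational maps it does. Every invariant parabolic basin attracts a critical orbit, so the excess of multiplicities stays bounded and $N_n(f)=d^n+O(1)$ (see \cite{Mi}). For continuous maps it does not. The map given in polar coordinates by
\begin{equation}\label{eq:example}
(r,\theta)\longmapsto(2r,d\theta)
\end{equation}
has no periodic points besides $0$ and $\infty$. Shub and Sullivan \cite{SS} showed that a $C^1$ map cannot behave in this way: the indices of its iterates at an isolated periodic point are bounded, hence there are infinitely many periodic points. Their bound depends on the point, and it gives no rate of growth. Shub asked (\cite{Sh1}; see also \cite[Problem 3]{Sh2}) whether every $C^1$ map of the sphere satisfies the \emph{growth rate inequality}
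\begin{equation}\label{eq:rate}
\limsup_{n\to\infty}\frac1n\log N_n(f)\geq\log|d|.
\end{equation}

The corresponding inequality for topological entropy is a theorem of Misiurewicz and Przytycki \cite{MP}. Inequality \eqref{eq:rate} itself has been obtained when $f$ preserves some additional structure. Pugh and Shub \cite{PS} and Misiurewicz \cite{Mis} treated maps which preserve the foliation by latitudes. Iglesias, Portela, Rovella and Xavier proved it for classes of annulus maps \cite{IPRX1} (see also \cite{HIPRVX}), and then took up the case of branched coverings. Apart from degenerate cases like \eqref{eq:example}, they established \eqref{eq:rate} for branched coverings having a completely invariant simply connected region with locally connected boundary \cite{IPRX2}, and for Thurston maps with non-hyperbolic orbifold \cite{IPRX3}. For expanding Thurston maps an exact count is due to Li \cite{Li}. To our knowledge the question has remained open for general $C^1$ branched coverings, already in degree two.

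Our aim is to settle it for all branched coverings. Recall that $f$ is a \emph{branched covering} if near each point $x$ it has the form $z\mapsto z^e$ in suitable topological charts. We allow $f$ to reverse orientation. The integer $e=\deg_xf\geq1$ is the \emph{local degree}, and $x$ is a \emph{critical point} if $e\geq2$. A point $p$ of exact period $q$ is called a \emph{sink} if it lies in the interior of arbitrarily small closed disks $B$ with $f^q(B)\subset\intr B$. A point $p$ is \emph{exceptional} if $f^{-2}(p)=\{p\}$. A cycle is \emph{critical} if it contains a critical point.

In \eqref{eq:example} the index is absorbed by a critical fixed point which is not a sink. Our first statement is elementary, and describes how large such an effect can be. It is the only place where smoothness enters the count.

\begin{propA}
Let $f$ be a branched covering of degree $d$, with $|d|\geq2$. Then $f$ has finitely many critical cycles, and the following hold.
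\begin{enumerate}
\item There is $\lambda\in(1,|d|)$ such that $\deg_pf^n\leq\lambda^n$ whenever $f^n(p)=p$ and $p$ is not exceptional.
\item If $f$ is $C^1$, then every point of a critical cycle is a sink.
\end{enumerate}
\end{propA}

We next count fixed points for a class of model maps, in which all the branching takes place over attracting fixed points. A continuous map $g:S^2\to S^2$ is a \emph{trapped covering} with \emph{marked set} $P$ if $2\leq\#P<\infty$ and
\begin{itemize}
\item[(i)] $g$ is constant and equal to $p$ in a neighborhood of each $p\in P$;
\item[(ii)] setting $\Sigma:=S^2\setminus P$ and $\Sigma':=g^{-1}(\Sigma)$, the map $g:\Sigma'\to\Sigma$ is a covering which preserves orientation everywhere (we then put $\sigma:=1$) or reverses it everywhere ($\sigma:=-1$).
\end{itemize}
Two fixed points of $g$ in $\Sigma$ are in the same \emph{class} if they are joined by a path $\gamma$ in $\Sigma'$ such that $\gamma$ and $g\circ\gamma$ are homotopic in $\Sigma$ with fixed endpoints. There are finitely many classes, and each one has a fixed point index.

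\begin{thmB}
Let $g$ be a trapped covering of degree $d$ with marked set $P$. Then every class $\NN$ satisfies $\sigma\ind(\NN)\leq1$. Consequently there are at least $\sigma(1+d-\#P)$ classes of index $\sigma$.
\end{thmB}

An arbitrary branched covering can be turned into a trapped covering at a small cost, whatever its critical orbits do. This leads to our main result.

\begin{mainthm}
Let $F$ be a branched covering of degree $d$, with $|d|\geq2$. Let $C$ be the set of fixed critical points, let $C^*\subset C$ consist of those which are not sinks, and let $k$ be the number of critical values outside $C$. Then
\[
\#\Fix(F)\ \geq\
\begin{cases}
d+1-k-\sum_{p\in C^*}(\deg_pF-1)&\text{if } d>0,\\[2pt]
|d|-1-\sum_{p\in C^*}(\deg_pF-1)&\text{if } d<0.
\end{cases}
\]
\end{mainthm}

Equality occurs in every degree (Remark~\ref{rem:sharp}). The substance is in the case $d>0$. When $d<0$ and $C=\emptyset$ the bound also follows from a theorem of Bonino \cite{Bo}, by which an isolated fixed point of an orientation reversing local homeomorphism has index $-1$, $0$ or $1$. In the orientation preserving case every integer can occur as an index.

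The proof shares the idea of counting by indices with the Separation Theorem of Goldberg and Milnor \cite{GM} for polynomials, in the form given to it by Benini and Fagella \cite{BF} for entire maps. There, fixed rays cut the plane into regions, and an index computation in each region is compared with a global count. The outcome is that each region holds exactly one interior fixed point or one \emph{virtual} fixed point, that is, an invariant parabolic basin. The argument of \cite{BF} counts fixed points directly and does not follow critical orbits, which is also a feature of ours.

A branched covering has neither rays nor parabolic basins, but there is a loose analogy. The role of a virtual fixed point is played by a translation arc through a critical value, which we collapse to an actual attracting fixed point. The separation takes place in a tree, on which a branch of the inverse map acts. Fixed points cut this tree into regions, each region is adjacent to at most one fixed point of positive index, and we conclude by comparing the number of regions with the number of cuts. Two further ingredients are borrowed. Translation arcs go back to Brouwer (see \cite{Gu}). The bound in Theorem B is the version for inverse branches of the index bound for self-maps of graphs and surfaces (see Jiang \cite{Ji2}), and the way we use the direction of displacement in a tree is familiar from \cite{GT}.

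The degree of $f^n$ grows exponentially, while its number of critical values grows at most linearly. Applying the Main Theorem to iterates therefore gives the following.

\begin{thmC}
Let $f$ be a branched covering of degree $d$, with $|d|\geq2$, and let $m\leq 2|d|-2$ be its number of critical values.
\begin{enumerate}
\item If all points of critical cycles are sinks, in particular if $f$ is $C^1$, then
\[
N_n(f)\geq|1+d^n|-mn\qquad\text{for all } n\geq1.
\]
\item If all exceptional points are sinks, in particular if there are none, then there exist $c>0$ and $\lambda<|d|$ such that $N_n(f)\geq|d|^n-c\lambda^n$ for all $n\geq1$.
\end{enumerate}
\end{thmC}

\begin{corD}
Let $f:S^2\to S^2$ have degree $d$, with $|d|\geq 2$. Then $\liminf N_n(f)/|d|^n\geq1$, and hence \eqref{eq:rate} holds, in each of the following cases.
\begin{enumerate}
\item $f$ is a $C^1$ branched covering.
\item $f$ is $C^1$ and the set $\{\det Df=0\}$ is finite or, more generally, totally disconnected.
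\item $f$ is a continuous branched covering whose exceptional points, if any, are sinks.
\end{enumerate}
\end{corD}

Thus a branched covering can violate \eqref{eq:rate} only if its second iterate is a topological polynomial for which a totally invariant point fails to be a sink. Such examples exist (Remark~\ref{rem:exceptional}). We stress that Shub's question for $C^1$ maps with folds is not answered here.

Finally, we obtain a topological form of Fatou's bound on the number of invariant parabolic basins.

\begin{corE}
Let $F$ be a branched covering of degree $d\geq2$ with finitely many fixed points, and suppose that its fixed critical points are sinks. With $k$ as in the Main Theorem,
\[
\sum_{p\in\Fix(F)}\bigl(\ind(F,p)-1\bigr)\leq k.
\]
\end{corE}

The paper is organized as follows. Section~\ref{sec:tools} contains a Structural Lemma, which places each critical value on a translation arc, and the collapsing maps used later. Proposition A is proved in Section~\ref{sec:critical}. Section~\ref{sec:index} collects what we need about indices and homotopies, and Section~\ref{sec:global} proves Theorem B. The Main Theorem is proved in Section~\ref{sec:local}, and its consequences in Section~\ref{sec:cor}.

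\section{Tools and preliminary constructions}\label{sec:tools}

\subsection{Branched coverings and the structural lemma}

Let $F$ be a branched covering of degree $d$, with $|d|\geq2$. We use the following standard facts. The map $F$ is open, every point has $|d|$ preimages counted with local degree, and $F$ is a covering over the complement of its critical values. The Riemann--Hurwitz formula reads
\[
\sum_x(\deg_xF-1)=2|d|-2.
\]
In particular there are at least $2$ and at most $2|d|-2$ critical values. If $W$ is a sufficiently small open disk around $F(x)$, then the component $U$ of $F^{-1}(W)$ containing $x$ is a small disk, and $F:U\setminus\{x\}\to W\setminus\{F(x)\}$ is a covering with $\deg_xF$ sheets.

\begin{lem}[\bf Structural Lemma]\label{lem:structural}
Let $F$, $C$ and $k$ be as in the Main Theorem, and assume that $\Fix(F)$ is finite. Then there is a branched covering $F^*$ of degree $d$ with the following properties.
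\begin{itemize}
\item[(a)] $F^*$ has the same fixed points as $F$, and coincides with $F$ near each of them.
\item[(b)] The critical values of $F^*$ are the points of $C$ and $k$ further points $v_1,\dots,v_k$, which are neither fixed nor critical.
\item[(c)] There are pairwise disjoint arcs $\alpha_i\ni v_i$, containing no fixed or critical point of $F^*$, such that $\alpha_i$ joins a point $x_i$ to $F^*(x_i)$. Moreover, if $y$ and $F^*(y)$ both lie on $\alpha_i$, then both are endpoints of $\alpha_i$.
\end{itemize}
\end{lem}

We prove the lemma in the next two subsections.

\subsection{Moving the critical values}

Let $v$ be a critical value outside $C$. Any critical point $c$ with $F(c)=v$ is different from $v$, since otherwise $v\in C$. Choose pairwise disjoint small open disks $W_v$ around these $k$ values, disjoint from $C$. We take them so small that, for each critical point $c$ over $v$, the component $U_c$ of $F^{-1}(W_v)$ containing $c$ is a disk as above and is disjoint from $W_v$.

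Let $\eta_v$ be a compactly supported homeomorphism of $W_v$ which takes $v$ to a point that is neither fixed nor critical for $F$. Define $F^*:=\eta_v\circ F$ on each $U_c$, where $v=F(c)$, and $F^*:=F$ elsewhere. This is a branched covering with the same degree and the same critical points as $F$. Both maps send $U_c$ into $W_v$, so neither has a fixed point in $U_c$, and they agree outside a compact subset of $\bigcup U_c$. This gives (a), and (b) holds with the points $\eta_v(v)$ as $v_1,\dots,v_k$.

\subsection{Translation arcs}

We now write $F$ for $F^*$. Let $E$ be the finite set formed by the fixed points, the critical points and the critical values. Since $F$ is finite-to-one and has finitely many fixed points, we can choose $a_1,\dots,a_k$ so that the $2k$ points $a_i,F(a_i)$ are distinct and lie outside $E$. Finitely many disjoint arcs and points do not separate the sphere. We can therefore join $v_i$, $a_i$ and $F(a_i)$ by an arc for each $i$, and thicken these arcs to pairwise disjoint closed disks $B_i$ such that
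\[
v_i,\ a_i,\ F(a_i)\in\intr B_i\qquad\text{and}\qquad B_i\cap E=\{v_i\}.
\]

Identify $B_i$ with the closed unit disk, with $v_i$ at the center. Let $B$ be the smallest concentric closed disk which meets its own image. It exists because $a_i,F(a_i)\in B_i$, and its radius is positive because $v_i$ is not fixed. By minimality, no point of $\intr B$ is mapped into $\intr B$. Since $F$ is open, no point of $\intr B$ is mapped to $\partial B$. Since $F$ is continuous, no point of $\partial B$ is mapped into $\intr B$. Hence
\[
y\in B\ \text{ and }\ F(y)\in B\quad\Longrightarrow\quad y,F(y)\in\partial B.
\]
Let $x_i$ be such a point $y$. It is not fixed, so $x_i\neq F(x_i)$. The union $\alpha_i$ of the two radii of $B$ ending at $x_i$ and $F(x_i)$ satisfies (c). This completes the proof of the Structural Lemma.

\subsection{Collapsing maps}

\begin{lem}[\bf Collapsing a convex set]\label{lem:collapse}
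Let $Q\subset\C$ be open and convex, and let $N\subset Q$ be compact and convex with $0\in N$. Let $\delta>0$ be such that $N^+:=\{w\in\C;\ \dist(w,N)\leq\delta\}$ is contained in $Q$, and define
\[
h(w):=\min\bigl\{1,\dist(w,N)/\delta\bigr\}\,w.
\]
Then $h(N)=\{0\}$, and $h:Q\setminus N\to Q\setminus\{0\}$ is an orientation preserving homeomorphism which preserves arguments. For $s\in[0,1]$, the map $h_s(w):=(1-s)w+sh(w)$ is the identity outside $N^+$ and sends $N^+$ into itself.
\end{lem}

\begin{proof}
On a half-line issuing from $0$ the function $\dist(\cdot,N)$ is convex and vanishes at $0$, so it is nondecreasing. Hence, after the half-line leaves $N$, the modulus $|h|$ increases strictly from $0$, and it equals $|w|$ outside $N^+$. Thus $h:Q\setminus N\to Q\setminus\{0\}$ is a continuous bijection. It is a homeomorphism by invariance of domain, and it preserves orientation because it is the identity outside $N^+$. The last claim holds because $N^+$ is convex and contains $0$.
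\end{proof}

\section{Critical cycles. Proof of Proposition A}\label{sec:critical}

There are finitely many critical points, hence finitely many critical cycles. Let $p$ lie on one of them, of exact period $q$, and put $e:=\deg_pf^q$. This number is the product of the local degrees of $f$ along the cycle, so $e\leq|d|^q$.

If $e=|d|^q$, then every point of the cycle has local degree $|d|$ and is the only preimage of its image. The Riemann--Hurwitz formula gives $q\leq2$, so $p$ is exceptional. Otherwise $e^{1/q}<|d|$, and $\deg_pf^n=(e^{1/q})^n$ for every multiple $n$ of $q$. Points on non-critical cycles have local degree $1$ for all iterates. This proves part 1.

Part 2 is the well-known reason why \eqref{eq:example} cannot be made smooth (compare \cite{PS}). Let $F:=f^q$ and suppose that $DF(p)\neq0$. By the inverse function theorem we can choose coordinates in the source and in the target such that
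\[
F(u,w)=(u,\varphi(u,w))
\]
on a rectangle around $p$. Since $F$ is open, no function $\varphi(u,\cdot)$ has a local extremum. So each of them is injective, and $F$ is injective near $p$. This contradicts $e\geq2$. Hence $DF(p)=0$, and every small round disk centered at $p$ is mapped by $F$ into its interior. \qed

\section{Tools: coincidences and homotopies}\label{sec:index}

In this section and the next, $g$ is a trapped covering and $P,\Sigma,\Sigma',\sigma$ are as in the introduction. The covering $g:\Sigma'\to\Sigma$ is proper, being the restriction of a map of the sphere to a full preimage. By (i), $\Sigma'$ is relatively compact in $\Sigma$.

The fixed points of $g$ in $\Sigma$ are the points where $g$ agrees with the inclusion $\Sigma'\to\Sigma$. We shall keep $g$ as it is and deform the inclusion.

\begin{defn}[\bf Coincidence classes]
A continuous map $\iota:\Sigma'\to\Sigma$, or a homotopy of such maps, is \emph{admissible} if its image is relatively compact in $\Sigma$. We put
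\[
\Coin(\iota):=\{y\in\Sigma';\ \iota(y)=g(y)\}.
\]
Two points of $\Coin(\iota)$ are in the same \emph{class} if they are joined by a path $\gamma$ in $\Sigma'$ such that $\iota\circ\gamma$ and $g\circ\gamma$ are homotopic in $\Sigma$ with fixed endpoints.
\end{defn}

If $\iota$ is admissible then $\Coin(\iota)$ is compact, because $g$ is proper. Nearby coincidences are in the same class, since both images of a short path lie in one small disk. Hence there are finitely many classes, and each is open and closed in $\Coin(\iota)$.

We use the coincidence index for maps between oriented surfaces (see \cite{Vi}, and \cite{Ji1} for fixed points). It assigns an integer to each compact open subset of $\Coin(\iota)$, and it has the following properties.
\begin{itemize}
\item It is additive, and it vanishes on the empty set.
\item At an isolated coincidence it is the winding number of $\iota-g$ along a small positively oriented circle, computed in oriented charts.
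\item If $Z$ is a compact open subset of $\{(y,t);\ \iota_t(y)=g(y)\}$, then the index of the slice $Z_t$ for $\iota_t$ is independent of $t$.
\item When $\iota$ is the inclusion, it is the fixed point index of $g$.
\end{itemize}

The next lemma is the usual invariance principle of Nielsen theory.

\begin{lem}[\bf Homotopy Lemma]\label{lem:homotopy}
Let $\iota_t$, $t\in[0,1]$, be an admissible homotopy. Then every class of $\iota_0$ with nonzero index has the same index as some class of $\iota_1$.
\end{lem}

\begin{proof}
The set $\{(y,t);\ \iota_t(y)=g(y)\}$ is compact. Call two of its points equivalent if they are joined by a path $s\mapsto(\gamma(s),t(s))$ in $\Sigma'\times[0,1]$ such that $s\mapsto\iota_{t(s)}(\gamma(s))$ and $g\circ\gamma$ are homotopic in $\Sigma$ with fixed endpoints. As before, each equivalence class $Z$ is compact and open. A path with both endpoints at level $t$ can be deformed into that level, so each slice $Z_t$ is either empty or a single class of $\iota_t$. Given a class of $\iota_0$ with nonzero index, write it as $Z_0$. Then $Z_1$ has the same index, so it is nonempty and is a class of $\iota_1$.
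\end{proof}

We now pass to one dimension. Since $\#P\geq2$, there is a strong deformation retraction $r_t$ of $\Sigma$ onto a wedge of circles $\Gamma\subset\Sigma$, with $r_0=\mathrm{id}$. We can choose it so that near each point of $\Gamma$ other than the vertex there are oriented coordinates $(u,w)$ in which $\Gamma=\{w=0\}$, $u$ is an affine parameter of the edge, and $r_1(u,w)=(u,0)$.

The set $\Gamma':=g^{-1}(\Gamma)$ is a finite graph covering $\Gamma$, and we parametrize its edges by means of $g$. The deformation $r_t$ lifts to a strong deformation retraction $r'_t$ of $\Sigma'$ onto $\Gamma'$, with $g\circ r'_t=r_t\circ g$.

\begin{lem}[\bf Reduction to a graph]\label{lem:graph}
The inclusion $\Sigma'\to\Sigma$ is admissibly homotopic to a map $\iota=\kappa\circ r_1'$, where $\kappa:\Gamma'\to\Gamma$ is piecewise affine and the following hold.
\begin{itemize}
\item[(a)] $\Coin(\iota)$ is a finite subset of $\Gamma'$ containing no vertex. Near each $y\in\Coin(\iota)$ the map $\kappa$ is affine, with slope $\mu(y)\neq1$.
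\item[(b)] The index at $y$ is $\sigma\sign(1-\mu(y))$.
\item[(c)] Two coincidences are in the same class if and only if they are joined by a path $\gamma$ in $\Gamma'$ such that $\kappa\circ\gamma$ and $g\circ\gamma$ are homotopic in $\Gamma$ with fixed endpoints.
\end{itemize}
\end{lem}

\begin{proof}
The homotopy $r_t|_{\Sigma'}$ is admissible because $\Sigma'$ is relatively compact in $\Sigma$. The homotopy $r_1\circ r_t'$ then leads to the map $(r_1|_{\Gamma'})\circ r_1'$. Finally we deform $r_1|_{\Gamma'}$ to a piecewise affine map $\kappa$ which sends no vertex of $\Gamma'$ to the vertex of $\Gamma$ and is in general position with respect to $g$ on each edge. The last two homotopies take values in $\Gamma$, so they are admissible.

If $\iota(y)=g(y)$, then $g(y)\in\Gamma$, so $y\in\Gamma'$ and $\kappa(y)=g(y)$. This gives (a). Take coordinates $(u,w)$ as above centered at $g(y)$, and pull them back by $g$ to coordinates centered at $y$. The latter are positively oriented exactly when $\sigma=1$. In these coordinates
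\[
(\iota-g)(u,w)=\bigl((\mu(y)-1)u,\,-w\bigr),
\]
which gives (b). For (c), replace a path $\gamma$ in $\Sigma'$ by $r_1'\circ\gamma$ and apply $r_1$ to the homotopy.
\end{proof}

\section{Global counting: proof of Theorem B}\label{sec:global}

Let $\iota$ and $\kappa$ be given by Lemma~\ref{lem:graph}, and let $\NN$ be a class of $\iota$. We call $y\in\NN$ \emph{positive} if $\mu(y)<1$ and \emph{negative} if $\mu(y)>1$. Let $a$ and $b$ be the numbers of positive and negative points in $\NN$, so that $\sigma\ind(\NN)=a-b$. By the Homotopy Lemma, the first claim of Theorem B will follow once we show that
\begin{equation}\label{eq:ab}
a-b\leq1.
\end{equation}

Let $\pi:T\to\Gamma$ be the universal covering, so that $T$ is a tree. Fix $y_0\in\NN$ and $t_0\in T$ with $\pi(t_0)=g(y_0)$. Since $g:\Gamma'\to\Gamma$ is a covering, there is a unique continuous map $j:T\to\Gamma'$ with $g\circ j=\pi$ and $j(t_0)=y_0$. Let $G:T\to T$ be the lift of $\kappa\circ j$ which fixes $t_0$, so that $\pi\circ G=\kappa\circ j$. Put
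\[
\Phi:=\Fix(G),\qquad H:=\{\tau \text{ deck transformation of }\pi;\ j\circ\tau=j,\ G\circ\tau=\tau\circ G\}.
\]
The group $H$ preserves $\Phi$ and acts freely on it.

\begin{lem}[\bf The class seen in the tree]\label{lem:tree}
The map $j$ induces a bijection $\Phi/H\to\NN$.
\end{lem}

\begin{proof}
If $t\in\Phi$, then $\kappa(j(t))=\pi(t)=g(j(t))$. The segment $[t_0,t]$ and its image under $G$ have the same endpoints, so they are homotopic in $T$. Projecting by $\pi$ shows that $j(t)\in\NN$.

Conversely, let $y\in\NN$ and let $\gamma$ be a path from $y_0$ to $y$ as in Lemma~\ref{lem:graph}(c). Lift $g\circ\gamma$ to a path $\widetilde\gamma$ in $T$ from $t_0$ to some point $t$. By uniqueness of lifts $j\circ\widetilde\gamma=\gamma$, so $j(t)=y$ and $G\circ\widetilde\gamma$ is the lift of $\kappa\circ\gamma$ starting at $t_0$. Lifts of homotopic paths have the same endpoint, hence $G(t)=t$.

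Finally, suppose that $t,t'\in\Phi$ and $j(t)=j(t')$. Then $\pi(t)=\pi(t')$, so $t'=\tau(t)$ for a deck transformation $\tau$. The maps $j\circ\tau$ and $j$ are lifts of $\pi$ under $g$ which agree at $t$, so they coincide. The maps $G\circ\tau$ and $\tau\circ G$ are then lifts of $\kappa\circ j$ under $\pi$ which agree at $t$, so they coincide too. Thus $\tau\in H$.
\end{proof}

It follows that $\Phi$ meets each edge of $T$ in a finite set and contains no vertex. Near $t\in\Phi$ the map $G$ is affine with slope $\mu(j(t))$, and we call $t$ positive or negative according to the type of $j(t)$. A \emph{region} is a connected component of $T\setminus\Phi$. Each point of $\Phi$ lies on the boundary of exactly two regions.

\begin{lem}[\bf Separation of positive points]\label{lem:separation}
The boundary of a region contains at most one positive point.
\end{lem}

\begin{proof}
Suppose that it contains two, $t$ and $t'$. Then the open segment $(t,t')$ contains no point of $\Phi$. Order $[t,t']$ from $t$ to $t'$, let $\rho:T\to[t,t']$ be the nearest point retraction, and put $\psi:=\rho\circ G$. The slopes at $t$ and $t'$ are smaller than $1$. Hence, for $w\in(t,t')$, we have $\psi(w)<w$ near $t$ and $\psi(w)>w$ near $t'$.

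Let $u$ be the first point of $(t,t')$ with $\psi(u)=u$, so that $\psi(w)<w$ on $(t,u)$. Since $G(u)\neq u$, the point $G(u)$ lies outside $[t,t']$. The retraction $\rho$ is locally constant outside $[t,t']$, so $\psi$ equals $u$ in a neighborhood of $u$. Then $\psi(w)=u>w$ for $w$ slightly smaller than $u$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Consider the graph whose vertices are the regions and whose edges are the points of $\Phi$, each point joining the two regions adjacent to it. This graph is connected because $T$ is. By Lemma~\ref{lem:tree}, its quotient by $H$ is a connected graph with $a+b$ edges. Hence there are at most $a+b+1$ orbits of regions.

Now consider the pairs $(t,R)$, where $t$ is a positive point and $R$ is a region adjacent to $t$. Since $H$ acts freely on $\Phi$, these pairs form exactly $2a$ orbits. By Lemma~\ref{lem:separation} the region $R$ determines the pair, so there are at least $2a$ orbits of regions. Comparing the two counts gives $2a\leq a+b+1$, which is \eqref{eq:ab}.

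For the second claim, the fixed points of $g$ on the sphere have total index $1+d$. Each point of $P$ has index $1$, since $g$ is constant near it. So the numbers $\sigma\ind(\NN)$, over all classes $\NN$ of fixed points in $\Sigma$, add up to $\sigma(1+d-\#P)$. They are integers not larger than $1$, hence at least $\sigma(1+d-\#P)$ of them are equal to $1$.
\end{proof}

\section{Local counting. Proof of the Main Theorem}\label{sec:local}

We may assume that $\Fix(F)$ is finite. Replacing $F$ by the map $F^*$ of the Structural Lemma changes none of the quantities in the statement, so we assume that $F$ has properties (b) and (c) of that lemma.

The plan is to collapse a small convex set around each arc $\alpha_i$ and around each point of $C$. This produces a trapped covering, to which Theorem B applies. We have no control on the number of fixed points created in the process, but we can control the number of classes to which they belong.

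\subsection*{Construction of the trapped covering}

Since $x_i$ is not critical, $F$ is a homeomorphism near $x_i$. So there is a short arc $\alpha_i^-$ issuing from $x_i$ which $F$ maps onto a subarc of $\alpha_i$ ending at $F(x_i)$. By property (c) we have $\alpha_i^-\cap\alpha_i=\{x_i\}$, so $\alpha_i^-\cup\alpha_i$ is an arc. By the Schoenflies Theorem there is a chart in which
\[
\alpha_i^-=[-1,0],\qquad\alpha_i=[0,1],\qquad x_i=0,\qquad F(x_i)=1.
\]
In this chart let $Q_i$ be the open rectangle $(-\epsilon,1+\epsilon)\times(-\epsilon,\epsilon)$, with $0<\epsilon<1/2$.

For $p\in C$ let $Q_p$ be a small open disk around $p$, identified with the unit disk so that $p=0$. If $p$ is a sink, we choose it so that $F(\overline{Q_p})\subset Q_p$. We take $\epsilon$ and the disks so small that all the sets $Q_i$ and $Q_p$ have pairwise disjoint closures, and that these closures contain no fixed points of $F$ other than the centers $p$.

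In each of these sets we apply Lemma~\ref{lem:collapse}, with a small $\delta>0$ to be specified below, and with the following choice of $N$:
\begin{itemize}
\item in $Q_i$, the closed $\delta$-neighborhood of $[0,1]$;
\item in $Q_p$ with $p\in C^*$, the closed disk of radius $\delta$ centered at $0$;
\item in $Q_p$ with $p$ a sink, a closed disk centered at $0$ which contains $F(\overline{Q_p})$ in its interior.
\end{itemize}
Let $h:S^2\to S^2$ be equal to the resulting collapsing map in each of these sets, and to the identity elsewhere. Put
\[
g:=h\circ F,\qquad P:=\{x_1,\dots,x_k\}\cup C.
\]

The map $h$ is homotopic to the identity, so $g$ has degree $d$. Each point of $P$ is mapped by $F$ into the interior of the corresponding set $N$, so $g$ satisfies (i). The complement of the sets $N$ contains no critical value of $F$, and $h$ maps it homeomorphically onto $S^2\setminus P$, preserving orientation. So $g$ satisfies (ii) with $\sigma=\sign d$. Finally, $\#P=k+\#C$ is the number of critical values of $F$, which is at least $2$. Hence $g$ is a trapped covering.

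Observe that $h$ preserves each set $Q_i$, $Q_p$ and is the identity outside their union. Thus the fixed points of $g$ outside this union are exactly the points of $\Fix(F)\setminus C$, while the fixed points inside one of the sets depend only on the value of $\delta$ chosen there. The new fixed points form the sets
\[
Y_i:=\Fix(g)\cap Q_i\setminus\{x_i\},\qquad Y_p:=\Fix(g)\cap Q_p\setminus\{p\}.
\]
Let $y$ be a point of one of these sets. Then $F(y)\notin N$, since otherwise $y=g(y)=0$. Also $F(y)\in N^+$, since otherwise $y=g(y)=F(y)$. Therefore
\begin{equation}\label{eq:new}
F(y)\in N^+\setminus N\qquad\text{and}\qquad y\in N^+.
\end{equation}

\subsection*{The new fixed points}

\begin{lem}[\bf Near a translation arc]\label{lem:arc}
If $\delta$ is small enough, then $Y_i$ is contained in a single class of $g$, and its index is $-1$.
\end{lem}

\begin{proof}
Let $W\subset Q_i$ be a small round disk centered at $1$, contained in $\{\Re w>0\}$. We choose it so that the component $U$ of $F^{-1}(W)$ containing $0$ lies in $Q_i$ and is mapped homeomorphically onto $W$.

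As $\delta\to0$, the compact sets $N^+\cap F^{-1}(N^+)$ decrease to $\alpha_i\cap F^{-1}(\alpha_i)$. By property (c), this set is either $\{0\}$ or $\{0,1\}$, and in the second case $F(1)=0$. In that case a point $y$ close to $1$ is not fixed by $g$, because $|g(y)|\leq|F(y)|$ is small. So \eqref{eq:new} shows that $Y_i\subset U$ for small $\delta$. We also take $\delta$ smaller than the radius of $W$, so that $W\setminus N$ is path connected.

Let $y,y'\in Y_i$. Join $F(y)$ to $F(y')$ by a path in $W\setminus N$, and pull it back by $F|_U$ to a path $\gamma$ from $y$ to $y'$. Consider the slit rectangle
\[
Q_i':=Q_i\setminus(-\epsilon,0],
\]
which is simply connected and contained in $\Sigma=S^2\setminus P$. The path $\gamma$ lies in $Q_i'$, because $F$ maps the slit into $\alpha_i\subset N$. The path $g\circ\gamma$ lies in $Q_i\cap\{\Re w>0\}\subset Q_i'$, because $h$ preserves arguments. Hence $\gamma$ lies in $\Sigma'$ and is homotopic to $g\circ\gamma$ in $\Sigma$. So $y$ and $y'$ are in the same class.

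By the argument which gave \eqref{eq:new}, the fixed points in $Q_i$ of the maps $h_s\circ F$ stay in the compact set $N^+$ for all $s\in[0,1]$. Since $F$ has no fixed points in $Q_i$, the total index of $g$ in $Q_i$ is $0$. The point $x_i$ has index $1$, so $Y_i$ has index $-1$.
\end{proof}

\begin{lem}[\bf Near a fixed critical point]\label{lem:critical}
Let $p\in C$ and $e:=\deg_pF$. If $p$ is a sink, then $Y_p=\emptyset$. If $p\in C^*$ and $\delta$ is small enough, then $Y_p$ meets at most $e-\sigma$ classes of $g$.
\end{lem}

\begin{proof}
If $p$ is a sink, then $g$ is constant on $Q_p$ by the choice of $N$.

Let $p\in C^*$. Choose a small round disk $W\subset Q_p$ centered at $0$ such that the component $U$ of $F^{-1}(W)$ containing $0$ is a disk in $Q_p$, and $F:U\setminus\{0\}\to W\setminus\{0\}$ is a covering with $e$ sheets. Take $\delta$ so small that $N^+\subset U\cap W$. Then
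\[
A:=U\cap F^{-1}(W\setminus N)
\]
is an annulus surrounding $0$. It is contained in $\Sigma'$, and it contains $Y_p$ by \eqref{eq:new}. A loop which generates $\pi_1(A)$ and winds once around $0$ is mapped by $F$, and therefore by $g$, to a loop which winds $\sigma e$ times around $0$.

Assume that $Y_p\neq\emptyset$ and fix $y_0\in Y_p$. For $y\in Y_p$ and a path $\gamma$ in $A$ from $y_0$ to $y$, let $\nu(\gamma)$ be the winding number around $0$ of the loop formed by $g\circ\gamma$ and the reverse of $\gamma$. Adding a generating loop to $\gamma$ changes $\nu(\gamma)$ by $\pm(\sigma e-1)$. So $\nu$ defines a map from $Y_p$ to the integers modulo $|\sigma e-1|=e-\sigma$.

If $y$ and $y'$ have the same residue, we can choose paths $\gamma$ and $\gamma'$ to them with $\nu(\gamma)=\nu(\gamma')$. The path from $y$ to $y'$ formed by the reverse of $\gamma$ and by $\gamma'$ is then homotopic to its image under $g$ in $Q_p\setminus\{0\}\subset\Sigma$. So $y$ and $y'$ are in the same class.
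\end{proof}

\subsection*{The final counting}

Fix the numbers $\delta$ so that both lemmas hold. The fixed points of $g$ in $\Sigma$ are the $\#\Fix(F)-\#C$ points of $\Fix(F)\setminus C$, together with the sets $Y_i$ and the sets $Y_p$ with $p\in C^*$.

Suppose first that $d>0$. By Theorem B there are at least $d+1-k-\#C$ classes of index $1$. By Lemma~\ref{lem:arc}, a class which is a union of sets $Y_i$ has negative index. So every class of index $1$ contains a point of $\Fix(F)\setminus C$ or meets some $Y_p$. By Lemma~\ref{lem:critical},
\[
d+1-k-\#C\ \leq\ \#\Fix(F)-\#C+\sum_{p\in C^*}(\deg_pF-1),
\]
which is the first inequality of the Main Theorem.

Suppose now that $d<0$. By Theorem B there are at least $|d|-1+k+\#C$ classes of index $-1$. The sets $Y_i$ meet at most $k$ classes in all. Hence
\[
|d|-1+k+\#C\ \leq\ \#\Fix(F)-\#C+k+\sum_{p\in C^*}(\deg_pF+1).
\]
Since $\#C^*\leq\#C$, this gives the second inequality and completes the proof. \qed

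\begin{rem}\label{rem:sharp}
Equality holds in the following examples, where $D\geq2$.
\begin{itemize}
\item The polynomial $z+z^D$ has two fixed points. Here $C=\{\infty\}$, $C^*=\emptyset$ and $k=D-1$.
\item The map \eqref{eq:example} with $d=D$ has two fixed points. Here $C=\{0,\infty\}$, $C^*=\{0\}$ and $k=0$.
\item The map $z\mapsto\bar z^{\,-D}$ has degree $-D$ and $D-1$ fixed points. Here $C=\emptyset$.
\end{itemize}
\end{rem}

\section{Proof of Theorem C and of Corollaries D and E}\label{sec:cor}

\begin{proof}[Proof of Theorem C]
We apply the Main Theorem to $F:=f^n$, which has degree $d^n$. Its critical values have the form $f^j(v)$, where $v$ is a critical value of $f$ and $0\leq j<n$. So $k\leq mn$, and for either sign of $d^n$ we obtain
\begin{equation}\label{eq:iterate}
N_n(f)\ \geq\ |1+d^n|-mn-\sum_{p\in C^*}(\deg_pf^n-1).
\end{equation}
Every fixed critical point of $f^n$ lies on a critical cycle of $f$, and a sink of $f$ which is fixed by $f^n$ is a sink of $f^n$. Under the hypothesis of part 1 we therefore have $C^*=\emptyset$. By Proposition A this hypothesis holds if $f$ is $C^1$.

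Under the hypothesis of part 2, the set $C^*$ consists of non-exceptional points on critical cycles of $f$. By Proposition A their number is bounded independently of $n$, and each contributes at most $\lambda^n$ to the sum in \eqref{eq:iterate}. Since $\lambda>1$, the term $mn$ is also $O(\lambda^n)$.
\end{proof}

\begin{proof}[Proof of Corollary D]
Cases 1 and 3 follow at once from Theorem C. For case 2 it is enough to see that $f$ is a branched covering. Let $S:=\{\det Df=0\}$. A compact totally disconnected set does not separate the sphere, so $\det Df$ does not change sign. A continuum with more than one point on which $f$ is constant would be contained in $S$, so the fibers of $f$ are totally disconnected. A $C^1$ map with these two properties is open, by a theorem of Titus and Young \cite{TY}. By Sto\"ilow's Theorem (see \cite{Wh}), a continuous open map of the sphere with totally disconnected fibers is a branched covering.
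\end{proof}

\begin{rem}\label{rem:exceptional}
The hypothesis in case 3 cannot be dropped, even if there is only one exceptional point. For $d\geq2$ let
\[
f(re^{i\theta}):=1+\frac{r}{2d}\,e^{id\theta},\qquad f(\infty):=\infty.
\]
This is a branched covering of degree $d$ whose only exceptional point is $\infty$. It is a contraction of the plane with Lipschitz constant $1/2$, so $N_n(f)=2$ for all $n$.
\end{rem}

\begin{proof}[Proof of Corollary E]
By the Lefschetz--Hopf Theorem the sum equals $d+1-\#\Fix(F)$. Since $C^*=\emptyset$, the Main Theorem shows that this is at most $k$.
\end{proof}

\end{document}
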